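\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\logl}{\log_\lambda}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}

\title[Unicritical Diffeomorphisms with Arbitrary Combinatorics]{A Priori Bounds for Unicritical Diffeomorphisms of the Disk with Arbitrary Combinatorics}
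\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Crovisier, Lyubich, Pujals and Yang showed that the deep renormalizations of a mildly dissipative, regularly unicritical diffeomorphism of the disk are thin H\'enon-like maps. For $C^3$-diffeomorphisms, we remove mild dissipativity, find the exact order of the thinness, and prove \emph{a priori} bounds. We also show that the limit set is a Cantor set. The combinatorics is arbitrary, whereas a priori bounds were previously known only for bounded type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The renormalization theory of unimodal maps starts from the real a priori bounds: every return map is a quadratic fold composed with a diffeomorphism of bounded distortion \cite{Su}, \cite{dMvS}. These bounds hold for every combinatorial type.

In dimension two, the theory was first developed for small perturbations of unimodal maps with stationary combinatorics \cite{dCLM}, \cite{H}. Crovisier, Lyubich, Pujals and Yang \cite{CLPY1} introduced a non-perturbative class, the regularly unicritical diffeomorphisms. They showed that under mild dissipativity the renormalizations of such a map become H\'enon-like and super-exponentially thin. A priori bounds \cite{CLPY2} and convergence of renormalization \cite{Y} were then obtained for combinatorics of bounded type. Unbounded type presents a new difficulty. The next return time may far exceed the time during which a thin map follows its one-dimensional profile.

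In this paper we prove a priori bounds for regularly unicritical maps of all combinatorial types. The H\'enon-like structure is obtained in the course of the proof, without mild dissipativity.

\subsection{Renormalizability}

Let $F:\Omega\to F(\Omega)\Subset\Omega$ be a diffeomorphism of a Jordan domain in $\bbR^2$. A Jordan domain $\cD$ is \emph{$R$-periodic} if $F^R(\cD)\Subset\cD$ and $F^i(\cD)\cap\cD=\varnothing$ for $0<i<R$. The map is \emph{infinitely renormalizable} if it has periodic domains $\cD^1\Supset\cD^2\Supset\ldots$ with periods $R_1<R_2<\ldots$. \emph{Bounded type} means that $R_{n+1}/R_n$ is bounded.

The \emph{pieces of level $n$} and the \emph{limit set} are
$$
K^n_j:=\bigcap_{k\ge0}F^{j+kR_n}(\cD^n)\quad(j\in\bbZ/R_n\bbZ),
\qquad
\Lambda:=\bigcap_n\bigcup_jK^n_j .
$$
The pieces of one level are disjoint continua, which $F$ permutes cyclically. The components of $\Lambda$ are the nested intersections of pieces, and none of them is periodic.

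\subsection{H\'enon-like maps}

A diffeomorphism from a square $I\times I$ into $\bbR^2$ is \emph{H\'enon-like} if it has the form $(x,y)\mapsto(f(x,y),x)$, where each $f(\cdot,y)$ has exactly one critical point and this point is non-degenerate. Its \emph{thinness} is the $C^{r-1}$-norm of $\partial_yf$.

\subsection{Regular unicriticality}

We write $z_k:=F^k(z)$.

\begin{defn}[{\cite{CLPY1}}]\label{def}
An infinitely renormalizable map $F$ is \emph{$(\delta,\epsilon)$-regularly unicritical} if $\frac1k\log|\Jac F^k|$ converges uniformly on $\Lambda$ to a number $\log\lambda<0$, and the following hold.
\begin{enumerate}[i)]
\item There are $c\in\Lambda$ and a unit vector $v$ at $c$ whose iterates $v_k:=DF^kv$ satisfy $\|v_k\|=\lambda^ke^{o(k)}$ and $\|v_{-k}\|=e^{o(k)}$ as $k\to+\infty$. The strong-stable and center manifolds of $c$ have different curvatures $\kappa_s\ne\kappa_c$ at $c$.
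\item For every $t>0$ there is $L$ with the following property. If $p\in\Lambda$ and $|p-c_{-k}|\ge t\lambda^{\epsilon k}$ for $0\le k<N$, then some direction $E$ at $p$ satisfies $\|DF^k|_E\|\le L\lambda^{(1-\delta)k}$ for $k\le N$.
\end{enumerate}
\end{defn}

We use the invariant manifolds only through their curvatures. The number $\kappa_c$ is the limit of the curvature at $c$ of the image under $F^k$ of the line $c_{-k}+\bbR v_{-k}$. Likewise, $\kappa_s$ is the limit for the preimage of $c_k+\bbR v_k$. The condition on the Jacobian holds if $F|_\Lambda$ is uniquely ergodic and dissipative, as in \cite{CLPY1}. It also holds for every dissipative H\'enon map.

We index the pieces so that $c\in K^n_0$, and we put $\sigma_n:=\max\{|z-c| : z\in K^n_0\}$.

\subsection{Statements of the main results}

\begin{thmmain}
There is a universal constant $\delta_0>0$ with the following property. Let $r\ge3$, and let $F$ be an infinitely renormalizable $C^r$-diffeomorphism which is $(\delta_0,\epsilon)$-regularly unicritical for some $\epsilon>0$. Then there are affine coordinates $(x,y)$ centered at $c$, a constant $C$, and, for all large $n$, a $C^r$-diffeomorphism $\Psi^n=(\pi_n,x)$ from a quadrilateral $\cV^n$ onto a rectangle, such that the following hold.
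\begin{enumerate}[i)]
\item \emph{(Domains.)} We have $K^n_0\Subset\cV^n$ and $\cV^{n+1}\Subset\cV^n$. In particular, $\cV^n$ contains an $R_n$-periodic Jordan domain around $K^n_0$. If $R_{n+1}\le R_n^2/C$, then a vertical sub-strip of $\cV^n$ containing $\Lambda\cap K^n_0$ is $R_n$-periodic.
\item \emph{(Charts.)} We have
$$
\|(\Psi^n)^{\pm1}\|_{C^{r-1}}\le C
\qquad\text{and}\qquad
\|\Psi^{n+1}-\Psi^n|_{\cV^{n+1}}\|_{C^{r-1}}\le\lambda^{(1-o(1))R_n}.
$$
\item \emph{(Exact thinness.)} The chart $\Phi^n:=\sigma_n^{-1}(x\circ F^{R_n},x)$ differs from $\Psi^n$ by a reparametrization of each coordinate. The renormalization
$$
\cR^n(F):=\Phi^n\circ F^{R_n}\circ(\Phi^n)^{-1}=(f_n(x,y),x)
$$
is a $C^r$-H\'enon-like map on a square whose side lies in $[C^{-1},C]$. Moreover,
$$
C^{-1}\le\frac{|\partial_yf_n|\circ\Phi^n}{|\Jac F^{R_n}|}\le C
\qquad\text{and}\qquad
\|\partial_yf_n\|_{C^{r-1}}=\lambda^{(1+o(1))R_n}.
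$$
\item \emph{(A priori bounds.)} We have $f_n=h_n\circ p_n$, where $h_n$ is a diffeomorphism between intervals with $\|h_n^{\pm1}\|_{C^2}\le C$, and $\sup_y\|p_n(\cdot,y)-x^2\|_{C^2}\to0$.
\item \emph{(Limit set.)} The set $\Lambda$ is a Cantor set, and $F|_\Lambda$ is conjugate to an odometer. In particular, it is minimal and uniquely ergodic.
\end{enumerate}
\end{thmmain}

Thus the profiles $f_n(\cdot,0)$ are precompact in the $C^1$-topology, for any combinatorics. For a H\'enon map with Jacobian $b$, part iii) says that $|\partial_yf_n|$ is comparable to $|b|^{R_n}$.

\subsection{Relation to earlier work}

The Main Theorem of \cite{CLPY1} assumes mild dissipativity and ties $\epsilon$ to $\delta$. It bounds the thinness above by $\lambda^{(1-\delta^\alpha)R_n}$, and it has no counterpart of iv) or v). A priori bounds are proved in \cite{CLPY2} for $C^6$-maps with nested regular H\'enon-like returns of bounded type. By \cite{Y}, such maps are regularly unicritical. To our knowledge, iv) and v) are new for unbounded type. In the perturbative period-doubling case, precise asymptotics of the Jacobian were found in \cite{dCLM}.

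In two respects our statement is less general than that of \cite{CLPY1}. First, that theorem is stated for $r\ge2$, with bounds on the charts in $C^r$. We follow the later formulation in \cite{CLPY2} and \cite{Y}, where the charts lose one derivative and their rate of convergence is indexed by the shallower level. Second, \cite{CLPY1} asserts that the quadrilateral itself is periodic at all deep levels. At levels where $R_{n+1}>R_n^2/C$, we obtain only a periodic Jordan domain inside it. We do not address convergence of renormalization for unbounded type.

The proof uses no theorem from \cite{CLPY1}, \cite{CLPY2} or \cite{Y}, but it borrows ideas from them. The pinching of $\Lambda$ at $c$, the critical tunnels and the slow recurrence of $c$ come from \cite{CLPY1}; for slow recurrence, see also \cite{CP}. The reduction to dimension one by projecting along finite-time foliations comes from \cite{CLPY2}. We also use critical directions in the spirit of \cite{PR} and \cite{CP}, and bound periods and contracted direction fields in the spirit of \cite{BC} and \cite{WY}. The Denjoy--Schwartz, cross-ratio and shortest-interval arguments are adapted from the one-dimensional theory \cite{dMvS}.

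\subsection{Conventions}

We choose affine coordinates in which $c=0$, $v=(1,0)$ and $\kappa_c-\kappa_s=2$. We put
$$
u:=(0,1),\qquad d(z):=|z-c|,\qquad B(\rho):=\{d<\rho\},\qquad w_k:=DF^k(z)u .
$$
The number $\logl d$ is large and positive when $d$ is small. The letter $C$ denotes constants that do not depend on $n$ or on any time, and $A\asymp B$ means $C^{-1}\le A/B\le C$. We fix
$$
\eta=10^{-2},\quad \eta_1=10^{-4},\quad M=10^{12},\quad \eta_0=M^{-3},\quad \gamma=\delta_0=M^{-8}.
$$

\section{Presentation of the Main Concepts and Arguments}

Near $c$, the set $\Lambda$ is pinched around the center curve $y=\kappa_cx^2/2$. The curves that are contracted in the future are close to the parabolas $y=X+\kappa_sx^2/2$. We call them \emph{leaves}. Projection along the leaves onto the $y$-axis therefore acts on $\Lambda$ as the fold $X=x^2$. Sections \ref{sec:crit} and \ref{sec:leaves} make this precise for all orbits that are pinched at each approach to $c$, whether or not they lie in $\Lambda$.

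In Section \ref{sec:tubes} we cut an orbit at its \emph{free visits} to $c$, those which are not soon followed by a much closer one. Between consecutive free visits, the dynamics on the space of leaves is a fold up to a summable error.

The hypotheses concern only $\Lambda$, while a piece is a larger continuum. So a piece $K^n_j\neq K^n_0$ could pass above $c$ and be folded there, with no point of $\Lambda$ near the fold. We call this a \emph{secondary fold}, and we exclude it in Section \ref{sec:folds}. Such a piece would span many scales, and it would produce either a periodic point of too small a period or an attracting return near $c$. We then show that different pieces occupy essentially disjoint sets of leaves. These two steps replace mild dissipativity.

In Section \ref{sec:bounds} we find definite space around the piece whose projection is shortest, and we pull this space back by a cross-ratio inequality. The inequality is one-sided, so its error involves only the pieces and not the space around them. Section \ref{sec:returns} completes the proof.

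\section{The Critical Orbit}\label{sec:crit}

\subsection{Subexponential growth and slow recurrence}

Asymptotic points cannot lie in different pieces of the same level. A periodic orbit that attracts a point of a piece of level $n$ has period divisible by $R_n$.

\begin{prop}\label{subexp}
For every $\gamma'>0$, the set $\Lambda$ has a forward invariant neighborhood on which, for all $k\ge0$,
$$
\|DF^k\|_{C^{r-1}}\le C\lambda^{-\gamma'k},\qquad
|\Jac F^k|\ge C^{-1}\lambda^{(1+\gamma')k},\qquad
\|\Jac F^k\|_{C^{r-1}}\le C\lambda^{(1-\gamma')k}.
$$
\end{prop}

\begin{proof}
An ergodic measure on $\Lambda$ with a positive exponent would be hyperbolic. By Katok's theorem \cite{K} (see also \cite[\S2]{BCS}), the unstable manifold of a typical point would then meet the stable manifold of a periodic point. Unstable manifolds of points of $\Lambda$ lie in every trapping neighborhood of $\Lambda$, hence in $\Lambda$. So $\Lambda$ would contain a periodic point, which is false.

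The growth rate of $\max_\Lambda\|DF^k\|$ is the supremum of the top exponents of the ergodic measures \cite{Sc}, so it is at most $0$. The sets $F^l(\bigcup_iF^i\cD^n)$ form a basis of forward invariant neighborhoods of $\Lambda$. The bounds on $DF^k$ and $\Jac F^k$ for one large $k$ extend to such a neighborhood, and then to all $k$. The chain rule gives the higher derivatives.
\end{proof}

Let $\cN$ be the neighborhood for $\gamma'=\gamma$. All orbits considered below lie in $\cN$. For points tending to $\Lambda$, we may replace $\lambda^{\pm\gamma k}$ by $e^{o(k)}$. If also $k=O(\logl d)$ with $d\to0$, this factor is $d^{o(1)}$. Note that $\|DF^k(c)u\|\ge|\Jac F^k(c)|/\|v_k\|=e^{o(k)}$. In particular, $\bbR v$ is the only exponentially contracted direction at $c$.

\begin{lem}\label{slow}
\begin{enumerate}[i)]
\item If $p\in\Lambda$, $d(p)\le d$, $d$ is small and $l=\lceil\frac13\logl d\rceil$, then $\|DF^{2l}(p_{-l})\|\le d^{1/4}$.
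\item For every $\gamma'>0$ there is $C$ such that $\max(d(z),d(z_k))\ge C^{-1}\lambda^{\gamma'k}$ for all $z$ and all $k\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
For a unit vector $w$ at $c_{-l}$ we have $|\det(DF^lw,v)|\le\lambda^le^{o(l)}$. Hence $\|DF^{2l}(c_{-l})\|\le\lambda^le^{o(l)}$. On the ball of radius $d^{1/2}$ about $c_{-l}$, the inverse of $DF^l$ has norm at most $d^{-1/3-o(1)}$. So this ball contains $p_{-l}$, and i) follows.

Suppose $d(c_k)\le\lambda^{\gamma'k}$ for a large $k$ and some $\gamma'<1$. Then i) gives $\|DF^{k+l}(c)\|\le\lambda^{\gamma'k/4}e^{o(k)}$ with $l<k$, which is false. So $d(c_k)=e^{o(k)}$. This implies ii), because $|z_k-c_k|\le e^{o(k)}d(z)$ for $z$ near $c$.
\end{proof}

\subsection{Pinching}

Condition ii) of Definition \ref{def} is used only in the next statement.

\begin{prop}\label{conseq}
\begin{enumerate}[i)]
\item There are $\theta\in(0,\frac1{4M^2})$ and $\rho_*>0$ such that if $p\in\Lambda$ and $d(p)\le d\le2\rho_*$, then $|p_{-k}-c_{-k}|\le d^{2\theta}$ for $0\le k\le M^7\logl d$.
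\item There is $s_0$ with the following property. If a unit vector $w$ at $p\in\Lambda$ satisfies $\|DF^kw\|\le\lambda^{\eta_1k}$ for all $k\in\bbZ$, then $p=c_j$ with $|j|\le s_0$.
\item For every $\rho>0$ there are $\tau$ and a neighborhood of $\Lambda$ in which every orbit enters $B(\rho)$ during any $\tau$ consecutive iterates.
\end{enumerate}
\end{prop}

\begin{proof}
Let $D_n$ be the ball of radius $t\lambda^{\epsilon n}$ about $c_{-n}$, where $t$ is small. If $p\in D_n$, then $d(p_n)\le Ct\lambda^{\epsilon n/2}$. By hypothesis, there is $C_t$ such that a point $p\in\Lambda$ with
\begin{equation}\label{eq:irr}
\|DF^N(p)\|<C_t^{-1}\lambda^{2\delta_0N}
\end{equation}
lies in some $D_n$ with $n<N$.

\emph{Claim.} Suppose that for each $k\in[m,2m]$ the point $p_{-k}$ satisfies \eqref{eq:irr} for some $N\le3m$. Then $p_{-k}\in D_n$ for some $k\in[m,2m]$ and $n\in[m/2-1,3m]$.

To see this, put $k_0=2m$. While $k_s\ge m$, choose $n_s<3m$ with $p_{-k_s}\in D_{n_s}$, and put $k_{s+1}=k_s-n_s-1$. The approaches to $c$ at the times $n_s-k_s$ and $n_{s+1}-k_{s+1}$ are $n_{s+1}+1$ iterates apart. For small $t$, Lemma \ref{slow} ii) with $\gamma'=\epsilon/4$ gives $n_{s+1}+1\ge2(n_s+1)$. The numbers $n_s+1$ add up to more than $m$, so the last one exceeds $m/2$. This proves the claim.

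i) Let $m=\lceil M^7\logl d\rceil$. Lemma \ref{slow} i) gives $\|DF^{k+l}(p_{-k})\|\le d^{1/4-o(1)}$ for $k\in[m,2m]$, so the claim applies. Both $d(p)$ and $d(p_{n-k})$ are exponentially small in $m$. Hence $n=k$ by Lemma \ref{slow} ii). Thus $|p_{-k}-c_{-k}|\le d^{\epsilon M^7}$, and i) follows by iterating forward.

ii) The map $DF^k(p_{-k})$ sends the unit ball to within $\lambda^{k/2}$ of $\bbR w$ when $k$ is large. So $\|DF^{k+m}(p_{-k})\|\le\lambda^{\eta_1m}e^{o(m)}$ for $k\in[m,2m]$. By the claim, for every large $m$ there is $j_m$ with $|j_m|\le2m$ and $d(p_{j_m})\le\lambda^{\epsilon m/5}$. Lemma \ref{slow} ii) gives $j_m=j_{m+1}$. So $p=c_j$ for some $j$, and $w$ is parallel to $v_j$. Taking $k=-j$ gives $\|v_j\|\ge\lambda^{\eta_1j}$, which bounds $|j|$.

iii) Otherwise there is a minimal set $\Lambda'\subset\Lambda\setminus\{c\}$. For small $t$ it misses every $D_n$. So on $\Lambda'$ the ratio of the singular values of $DF^k$ grows uniformly exponentially, and $\Lambda'$ has a dominated splitting \cite{BG}. By \cite[Theorem B]{PS}, a compact invariant non-wandering set of a $C^2$ surface diffeomorphism, with a dominated splitting and no periodic points, is the union of a hyperbolic set and finitely many periodic closed curves. Both kinds of sets are excluded, because $\Lambda$ carries no positive exponent and has no periodic component.
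\end{proof}

\begin{defn}
A point $z$ is \emph{pinched at scale $d$}, where $d(z)\le d\le\rho_*$, if $|z_{-k}-c_{-k}|\le d^\theta$ for $0\le k\le M^4\logl d$. It is \emph{pinched} if this holds at every such scale $d>0$.
\end{defn}

We take $\rho_*$ small. Points of $\Lambda$ are pinched. By continuity, for any fixed $\rho$ and all large $n$, the points of the pieces of level $n$ are pinched at all scales $d\ge\rho$. By Lemma \ref{slow}, we may also assume that $d(c_j)\ge2\min(\rho_*,\lambda^{\eta_0j})$ for $j\ge1$. It follows that for small $\rho$,
\begin{equation}\label{eq:follow}
d(z)\le\rho,\ \ 1\le j\le M^6\logl\rho\quad\Longrightarrow\quad
d(z_j)\ge\min(\rho_*,\lambda^{\eta_0j})\ \text{ and }\ d(z_j)>\rho .
\end{equation}

\subsection{The center and stable curves}

\begin{lem}\label{center}
Fix $\kappa>0$. Let $|z-c_{-k}|\le\lambda^{\kappa k}$, and let $w$ be a vector at $z$ with $\|DF^kw\|\ge\lambda^{k/10}\|w\|$. Then near $z_k=(x,y)$, the image of the line $z+\bbR w$ under $F^k$ is the graph of a function $\chi$ with
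\begin{equation}\label{eq:center}
\chi^{(j)}(x)=\big(\kappa_cx^2/2\big)^{(j)}+O\big(e^{o(k)}|x|^{3-j}+\lambda^{k/2}\big),\qquad j=0,1,2 .
\end{equation}
The estimate for $j=0$ holds for $y$ without any assumption on $w$.
\end{lem}

\begin{proof}
Let $P=x\circ F^k$, and let $s$ be the linear coordinate orthogonal to $v_{-k}$ that vanishes at $c_{-k}$. We have $dP(v_{-k})=1$ at $c_{-k}$. So $(P,s)$ is a chart on the ball of radius $\lambda^{\kappa k/2}$ about $c_{-k}$, and both it and its inverse have $C^3$-norm $e^{o(k)}$.

In this chart, $F^k=(P,E(P,s))$, and $\partial_sE$ is the Jacobian. Hence $E-E(\cdot,0)$ has $C^2$-norm at most $\lambda^ke^{o(k)}$. Along the line, $s$ is a function of $P$ whose first two derivatives are at most $\lambda^{-3k/10}e^{o(k)}$. So $\chi$ is $\lambda^{k/2}$-close in $C^2$ to $E(\cdot,0)$.

The function $E(\cdot,0)$ vanishes to first order at $0$. The same computation, applied to the image of the line $c_{-k-1}+\bbR v_{-k-1}$, shows that $\partial_P^2E(0,0)$ changes by at most $\lambda^ke^{o(k)}$ when $k$ is replaced by $k+1$. So it equals $\kappa_c+O(\lambda^{k/2})$. Taylor's formula finishes the proof.
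\end{proof}

Consider functions $H=\xi\circ F^k$, where $\xi$ is a unit linear form. The level curves of $H$ have slope $\vartheta=-\partial_xH/\partial_yH$. Let $\tilde H=\tilde\xi\circ F^{k'}$ with $k'\in\{k,k+1\}$. Then
$$
\tilde\vartheta-\vartheta=\frac{\Jac F^k\cdot(\varphi\circ F^k)}{\partial_yH\,\partial_y\tilde H},
$$
where $\varphi$ is uniformly bounded in $C^{r-1}$. So at a point where $|\partial_yH|,|\partial_y\tilde H|\ge C^{-1}\lambda^{ak}$, we have
\begin{equation}\label{eq:wedge}
\|D^j(\tilde\vartheta-\vartheta)\|\le C\lambda^{(1-(j+2)(a+\gamma))k},\qquad 0\le j\le r-1 .
\end{equation}

Let $H^c_k$ be the function for which $\xi(v_k)=0$, and let $\vartheta^c_k$ be its slope. Suppose that $k\ge10\logl d$ and $k=O(\logl d)$. On $B(Cd)$ we have $|\partial_yH^c_k|=d^{o(1)}$, so $\vartheta^c_k$ has $C^2$-norm at most $d^{-o(1)}$. Also $\vartheta^c_k(c)=0$, and $\partial_x\vartheta^c_k(c)=\kappa_s+O(\lambda^{k/2})$ by \eqref{eq:wedge}. Hence on $B(Cd)$,
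\begin{equation}\label{eq:stable}
\vartheta^c_k=\kappa_sx+O\big(d^{-o(1)}(|y|+d^2)\big),\qquad
\partial_x\vartheta^c_k=\kappa_s+O(d^{1-o(1)}).
\end{equation}

\section{Regular Leaves}\label{sec:leaves}

\subsection{Admissible orbits}

A point $z$ is \emph{admissible at time $j$} if $d:=d(z_j)$ is at least $\rho_*/2$, or if
$$
d\ge\lambda^{\eta_1j}\qquad\text{and}\qquad |z_{j-k}-c_{-k}|\le d^{\theta/2}\quad\text{for } k=\lceil10\logl d\rceil .
$$
It is \emph{admissible up to time $N$} if it is admissible at all times $0<j<N$.

\begin{rem}\label{robust}
The condition at time $j$ holds if there is a pinched point $p$ with $d(p)\ge\min(\rho_*,\lambda^{\eta_1j/2})$ and $|z_{j-k}-p_{-k}|\le\frac1{10}\rho_*\lambda^{(j-k)/2}$ for $0\le k\le j/2$.
\end{rem}

\begin{prop}\label{growth}
There is $L_0$ such that if $z$ is close to $c$ and admissible up to time $N$, then $\|w_k\|\ge\lambda^{3\eta_1k}/L_0$ for $0\le k\le N$.
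\end{prop}

\begin{proof}
Put $\Theta(j)=\lambda^{-\eta_1j}\|w_j\|$. Call $j$ a \emph{record} if $\Theta(j)\ge\Theta(i)$ for all $i\le j$. Fix a small $\rho$. By Proposition \ref{conseq} ii) and compactness, there is $N_0>s_0$ such that the following holds for all $z$ close to $c$. If a record $j\ge N_0$ is not followed by another within $N_0$ iterates, then $d:=d(z_i)\le\rho$ for some $i$ with $|i-j|\le s_0$. Since $\|DF^k(c)u\|=e^{o(k)}$, every $z$ close to $c$ has a record in a fixed interval $[N_0,N_0']$.

Let $j$ and $i$ be as above, with $j+N_0\le N$. As $j$ is a record, $\|w_{i-k}\|\le C\lambda^{-\eta_1k}\|w_i\|$ for $k=\lceil10\logl d\rceil$. By Lemma \ref{center}, the point $z_i=(x,y)$ has $y=O(d^2)$, and $w_i$ has slope $\kappa_cx+O(d^{2-o(1)})$. Let $l=\lceil2\eta_1^{-1}\logl d\rceil$. By \eqref{eq:stable}, this slope differs from $\vartheta^c_l$ by at least $d$. So
$$
\|w_{i+l}\|\ge|dH^c_l(w_i)|\ge d^{1+o(1)}\|w_i\| .
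$$
By Proposition \ref{subexp}, $\|w_k\|\ge d^{3/2}\|w_i\|$ for all $k\in[i,i+l]$. In particular $\Theta(i+l)>\Theta(j)$, so the next record occurs by time $i+l$.

Thus every $k\in[N_0',N]$ either comes at most $N_0$ iterates after a record, or lies in such an interval $[i,i+l]$. Since $d\ge\lambda^{\eta_1i}$, the bound follows in both cases.
\end{proof}

\subsection{Leaves}

The function $H=\xi\circ F^N$ has \emph{horizon} $N$. It is \emph{$L$-regular at $z$} if $E=\ker dH(z)$ satisfies $\|DF^k|_E\|\le L\lambda^{(1-\eta)k}$ for $0\le k\le N$.

\begin{lem}\label{tri}
There is $L$ such that if $\|w_k\|\ge\lambda^{5\eta_1k}/(2L_0)$ for $k\le N$ and $|\xi(w_N)|\ge\lambda^{5\eta_1N}/(2L_0)$, then $\|DF^k|_E\|\le\frac L2\lambda^{(1-\eta/2)k}$ for $k\le N$.
\end{lem}

\begin{proof}
Take $\tau_0\in E$ with $|\det(\tau_0,u)|=1$. Write $DF^k\tau_0=s_kw_k+n_k$ with $n_k\perp w_k$. Then $\|n_k\|=|\Jac F^k|/\|w_k\|$. Moreover $|s_{k+1}-s_k|\le C\|n_k\|/\|w_k\|$ and $|s_N|\le\|n_N\|/|\xi(w_N)|$. Summing from $k$ to $N$ gives $|s_k|\le C\lambda^{(1-11\eta_1)k}$, and the claim follows.
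\end{proof}

We fix this $L$.

\begin{lem}\label{leaf}
There are $\rho_1$ and $N_1$ with the following properties. Let $H$ have horizon $N\ge N_1$ and be $L$-regular at a point $z\in Q:=[-\rho_1,\rho_1]^2$.
\begin{enumerate}[i)]
\item The level curve of $H$ through $z$ contains a graph over $|x|\le\rho_1$ with slope less than $1/10$. We call this graph a \emph{leaf}. On it, $H$ is $2L$-regular and $\|D^j\vartheta\|\le C$ for $j\le2$. Its $k$th image has length at most $\frac1{10}\rho_*\lambda^{(1-\eta)k}$ for $k\le N$.
\item Any leaf of horizon at least $N$ that meets this leaf stays within $\lambda^{N/2}$ of it.
\item Let $d$ be small with $N\ge10\logl d+1$, and suppose the leaf has a point with $|x|\le d$ and $|y|\le Cd^2$. Let $X$ be its height at $x=0$. Then for $|x|\le d$, on the leaf,
$$
y=X+\kappa_sx^2/2+O(d^{3-o(1)}),\quad
\vartheta=\kappa_sx+O(d^{2-o(1)}),\quad
\partial_x\vartheta=\kappa_s+O(d^{1-o(1)}).
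$$
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, wherever $H$ is $4L$-regular in $2Q$, its kernel is close to $\bbR v$. Follow the level curve for length $s\le3\rho_1$, from $z$ to $z'$, and assume that $H$ is $4L$-regular along the way. Then $|z_k-z'_k|\le4Ls\lambda^{(1-\eta)k}$.

Let $\ell_k$ and $\ell_k'$ be the differentials of $\xi\circ F^{N-k}$ at $z_k$ and $z_k'$. We have
\begin{equation}\label{eq:dual}
\|DF^k|_E\|=|\Jac F^k|\cdot\|\ell_k\|/\|\ell_0\| ,
\end{equation}
and so $C^{-1}\lambda^{\gamma k}\le\|\ell_k\|/\|\ell_0\|\le C\lambda^{-(\eta+\gamma)k}$. The same holds for $\ell'_k$. Now $\ell_N=\ell_N'$, and
$$
|\ell_k\wedge\ell_k'|\le|\Jac F(z_k)|\,|\ell_{k+1}\wedge\ell'_{k+1}|+C|z_k-z_k'|\,\|\ell_{k+1}\|\,\|\ell'_{k+1}\| .
$$
So the angle between $\ell_k$ and $\ell_k'$ is $O(s\lambda^{k/2})$. Hence the one-step factors of \eqref{eq:dual} at $z$ and $z'$ have ratio $1+O(s\lambda^{k/2})$. For small $\rho_1$, it follows that $H$ is $2L$-regular at $z'$. By continuity, the curve extends over $|x|\le\rho_1$.

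At a given point of the leaf, let $\vartheta^{(k)}$ be the slope of $(\ell_k/\|\ell_k\|)\circ F^k$. Then $\vartheta^{(0)}$ is constant and $\vartheta^{(N)}=\vartheta$. Apply \eqref{eq:wedge} with $a=\eta+\gamma$ and sum over $k$. This bounds $D^j\vartheta$ for $j\le2$ and proves i). It also shows that $\vartheta-\vartheta^{(k)}$ and $\vartheta^{(k)}-\vartheta^c_k$ are $O(\lambda^{k/2})$ in $C^1$ on $B(Cd)$, for $k=\lceil10\logl d\rceil$. So iii) follows from \eqref{eq:stable} by integrating along the leaf.

For ii), the function $H$ varies by at most $\lambda^{(1-\eta)N}$ along the second leaf. Within $\lambda^{N/4}$ of the first leaf, $|\partial_yH|\ge\lambda^{2\eta N}$.
\end{proof}

We take $\rho_1$ so small that Proposition \ref{growth} holds on $Q$, and that the lemma also holds with $2L$ in place of $L$. We write $\pi$ for the projection along the leaves of $H$ onto the $y$-axis. Near each leaf, $\pi$ has uniformly bounded $C^2$-norm, and $\partial_y\pi=1+O(|x|)$. A continuum in $Q$ with points on both sides of a leaf meets that leaf.

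Lemmas \ref{center} and \ref{leaf} give the following \emph{position estimate}. Let $(x,y)$ be pinched at a small scale $d$. Consider a leaf of horizon greater than $10\logl d+1$ with $\pi=X=O(d^2)$. Then
\begin{equation}\label{eq:pos}
\text{the height of $(x,y)$ above the leaf is }\ x^2-X+O(d^{3-o(1)}).
\end{equation}
In particular, a pinched point $z$ on a leaf with such a horizon, for $d=d(z)$, satisfies $\pi(z)=(1+o(1))\,d(z)^2$.

By Proposition \ref{growth} and Lemma \ref{tri}, a point of $Q$ that is admissible up to time $N\ge N_1$ lies on a leaf of horizon $N$. If it is admissible at all times, these leaves converge to a graph whose points are all asymptotic to it. We call this graph its \emph{stable leaf}.

\subsection{Free visits}

Fix a small $\rho$. Consider an orbit $z_0,\dots,z_N$ in the neighborhood given by Proposition \ref{conseq} iii). Put $d_j=d(z_j)$ for $j<N$, and choose $d_N\in[d(z_N),\rho]$. A \emph{visit} is a time $j$ with $d_j\le\rho$. A visit $j'$ \emph{blocks} an earlier visit $j$ if $d_{j'}<\lambda^{\eta_0(j'-j)}$. A visit that is not blocked is \emph{free}. In particular, $N$ is free.

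\begin{lem}\label{block}
If $j_0<\dots<j_l$ are visits, each blocked by the next, then $j_l-j_0\le2M^3\logl d_{j_l}$. For any time $j$, the first free visit $i\ge j$ satisfies $i-j<\tau+2M^3\logl d_i$.
\end{lem}

\begin{proof}
As $\rho$ is small, distinct visits are far apart. Apply Lemma \ref{slow} ii), with $\gamma'=\eta_0/4$, to the times $j_s$ and $j_{s+1}$. It gives $j_{s+1}-j_s\ge2(j_s-j_{s-1})$, which proves the first claim. For the second, start at the first visit from time $j$ on, and pass repeatedly to a blocking visit. This sequence cannot jump over $i$, since the jump would block $i$. So it ends at $i$.
\end{proof}

\begin{prop}\label{trivial}
We have $\bigcap_nK^n_0=\{c\}$.
\end{prop}

\begin{proof}
Consider the whole forward orbit of $c$. Since $d(c_j)=e^{o(j)}$, Lemma \ref{block} shows that every sequence of blocking visits is finite. So for arbitrarily small $\rho$ there is a free visit $j\ge1$. By \eqref{eq:follow}, the point $c_j$ is admissible at all times.

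Suppose $Z=\bigcap_nK^n_0$ is not a point. Then some small subcontinuum of $Z$ contains $c$ and a point $p\neq c$. Take $\rho\ll d(p)$. By \eqref{eq:pos}, the stable leaf of $c_j$ passes above $c$ and below $p$, so it meets $Z$. Hence $R_n$ divides $j$ for all $n$, which is absurd.
\end{proof}

So for every $\rho>0$ there is $\tilde\rho>0$ such that, for large $n$, each piece of level $n$ that meets $B(\tilde\rho)$ lies in $B(\rho)$.

\section{Tubes}\label{sec:tubes}

\subsection{Chains}

A \emph{tube} with \emph{base} $T$ is the union of the leaves of one function $H$ through the points of an interval $T$ of the $y$-axis.

Fix $\rho\le\rho_4\le\rho_3$, with $\rho$ small. Let $A_0$ be a continuum in a piece of large level, and put $A_j=F^j(A_0)$ and $a_j=\min_{A_j}d$. Choose a reference point $z_0\in A_0$ and a number $d_N$ which is small enough in terms of $\rho$. Visits refer to the orbit of $z_0$. We call $A_0,\dots,A_N$ a \emph{chain} if the following hold.
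\begin{enumerate}[(C1)]
\item $d\le\rho$ on $A_0$ and $d\le d_N$ on $A_N$, and $z_N$ is pinched at scale $d_N$.
\item For $0<j<N$, all points of $A_j$ are pinched. If $d_j\le\rho_3$, then $d_j^M\le d\le d_j^{1/M}$ on $A_j$. Otherwise, $a_j\ge\rho_4$.
\item The visit $0$ is free, and $N-i\ge30\logl a_i$ for every free visit $0<i<N$.
\end{enumerate}
When $A_0$ is a point, we take $\rho_3=\rho_4=\rho$.

Let $i$ be a free visit and $z\in A_i$. Then
\begin{equation}\label{eq:free}
d(z_j)\ge\min(\rho_*,\lambda^{\eta_1j/2})\qquad\text{for }0<j<N-i .
\end{equation}
Indeed, this follows from \eqref{eq:follow} when $j\le M^5\logl\rho$. For larger $j$, we have $d(z_j)\ge\min(\rho,\lambda^{\eta_0j})^M$. So $z$ is admissible up to time $N-i$.

Choose $\rho'$ so small that $\tau\le M^3\logl\rho'$. A free visit $i$ is \emph{deep} if $d_i\le\rho'$, and \emph{shallow} otherwise. Let $i<i'$ be consecutive free visits, and put $e=i'-i$. By Lemma \ref{block}, $e$ is bounded if $i'$ is shallow. If $i'$ is deep, then
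\begin{equation}\label{eq:e}
M^3\logl d_{i'}\le e\le3M^3\logl d_{i'} .
\end{equation}
Suppose $A_i$ lies in a tube, and put $I=\pi(A_i)$. The \emph{window} at $i$ is $[(\min I)^2,(\max I)^{1/2}]$ if $i$ is deep. If $i$ is shallow, it is the $\mu$-neighborhood of $I$, for a small constant $\mu$.

\subsection{Pulling back a tube}

\begin{prop}\label{pull}
There are $\rho'$, $\mu$ and $C$, depending only on $F$ and $\rho$, with the following properties. Let $i<i'$ be consecutive free visits of a chain, and put $e=i'-i$ and $d=d_{i'}$.
\begin{enumerate}[i)]
\item Suppose $i'<N$. Let $S'\supset A_{i'}$ be a tube for a function $H'$ of horizon at least $\max(C,30\logl a_{i'})$. Suppose that its base $T'$ lies in the window and contains $\pi'(A_{i'})$ in its interior. Then there are a tube $S\supset A_i$ for $H'\circ F^e$, with base $T$, and a $C^2$-diffeomorphism $\psi:T'\to T$, such that $F^e(S)\subset S'$ and $\pi=\psi\circ\pi'\circ F^e$. Moreover,
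\begin{equation}\label{eq:psi}
|\psi'|\le\lambda^{-6\eta_1e},\qquad
\Big|\frac{\psi''}{\psi'}(X)+\frac1{2X}\Big|\le CX^{-3/4}.
\end{equation}
If $i'$ is deep, then $|T|\le d^{1/(3M)}$.
\item Suppose $i'=N$. Fix $\kappa\in(0,\theta]$, and let $d$ be small in terms of $\kappa$. Let $T'\subset[-d^\kappa,d^\kappa]$ contain $x(A_N)$ in its interior. Then there are $S$, $T$ and $\psi$ as in i) for
$$
H'=\pi'=x,\qquad S'=\{x\in T',\ |y|\le C(x^2+\lambda^{e/2})\},
$$
with \eqref{eq:psi} replaced by $|\psi'|=d^{o(1)}$ and $|\psi''|\le d^{-o(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
First we give a criterion for regularity. Suppose that $z\in Q$, $z_e\in S'$, and
\begin{equation}\label{eq:crit}
\|w_k\|\ge\lambda^{5\eta_1k}/(2L_0)\ \ (k\le e),\qquad |d\pi'(w_e)|\ge\lambda^{5\eta_1e}.
\end{equation}
Lemma \ref{tri} controls the kernel of $d(H'\circ F^e)$ for $e$ iterates. After that, it is tangent to a leaf of $S'$. As $\rho$ is small, $L\lambda^{\eta e/2}\le1$. So $H'\circ F^e$ is $L$-regular at $z$, and $F^e$ maps the leaf of $z$ into a leaf of $S'$. The second inequality in \eqref{eq:crit} will also give the bound on $|\psi'|$.

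\emph{Deep case, including $i'=N$.} In i), put $\kappa=\theta$. By \eqref{eq:e} and pinching, $|z_i-c_{-e}|\le d^\theta$. Hence $\|DF^k(z_i)\|=d^{o(1)}$ for $k\le e$. The point $z_i$ lies on a leaf of horizon $e$, so $\|DF^k(z_i)u\|\asymp\|DF^k(z_i)\|$.

Let $\Gamma$ be the vertical segment of radius $d^{\kappa/2}$ about $z_i$. Along $\Gamma$, the vectors $w_k$ vary by at most $d^{\kappa/2-o(1)}$. So the first part of \eqref{eq:crit} holds on $\Gamma$, and $\|w_e\|=d^{o(1)}$. By Lemma \ref{center}, $F^e(\Gamma)$ is a graph over an interval containing $[-d^\kappa,d^\kappa]$, and it satisfies \eqref{eq:center}. The map $\phi=x\circ F^e|_\Gamma$ has $|\phi'|=d^{o(1)}$ and $|\phi''|\le d^{-o(1)}$. In case ii), we take $\psi=\pi\circ\phi^{-1}$.

In case i), consider the half of the graph $\chi$ that contains $z_{i'}$. It crosses each leaf of $S'$ once, at points where $d^{3M}\le|x|\le2d^{1/(2M)}$. Put $q(x)=\pi'(x,\chi(x))$, so that $q'=\partial_y\pi'\cdot(\chi'-\vartheta)$. Lemma \ref{leaf} iii) and \eqref{eq:center} give
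\begin{equation}\label{eq:q}
q=x^2+O(|x|^{3-o(1)}),\qquad q'=2x+O(|x|^{2-o(1)}),\qquad q''=2+O(|x|^{1-o(1)}).
\end{equation}
So $|d\pi'(w_e)|=|q'\phi'|\ge d^{4M}\ge\lambda^{\eta_1e}$, and \eqref{eq:crit} holds. The map $\psi=\pi\circ\phi^{-1}\circ q^{-1}$ satisfies $\psi''/\psi'=-1/(2X)+O(X^{-1/2-o(1)})$, and $|T|\le d^{1/(2M)-o(1)}$.

In both cases, $A_i$ is connected, contains $z_i\in S$, and avoids the two boundary leaves of $S$. So $A_i\subset S$.

\emph{Shallow case.} Here $e$ is bounded. Let $z\in A_i$ and $h=\lceil e/2\rceil$. Decompose $w_e$ into a vertical vector and a vector tangent to the leaf of $S'$. With Proposition \ref{growth}, this gives
$$
\lambda^{3\eta_1(e+h)}/L_0\le\|w_{e+h}\|\le C\lambda^{-\gamma h}|d\pi'(w_e)|+C\lambda^{-\gamma e}\lambda^{(1-\eta)h}.
$$
The constants here do not depend on $\rho$, and $e$ is large. So \eqref{eq:crit} holds at $z$ with a factor $2$ to spare. Hence it holds at all points of $F^{-e}(S')$ within a uniform distance of $A_i$.

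The leaves through $A_i$ form a tube. The induced map from its base onto $\pi'(A_{i'})$ has derivative bounded away from $0$ and bounded second derivative. We extend this map along vertical segments issuing from the two extreme leaves. If $\mu$ is small, it covers $T'$ before \eqref{eq:crit} can fail. Since $X$ is bounded below on $T'$, \eqref{eq:psi} follows.
\end{proof}

Applying the proposition repeatedly, we see that at each free visit $i<N$, the set $A_i$ lies in a tube for $x\circ F^{N-i}$.

\begin{lem}\label{graph}
Let $S_0$ be obtained by pulling back an interval $T'$ along a chain from time $N$ to time $0$. Suppose that $d_i\ge d_N^2$ at all free visits $i>0$. Then $F^N$ maps each vertical cross-section of $S_0$ onto a graph over $T'$. This graph satisfies \eqref{eq:center} with error $O(d_N^{-o(1)}|x|^{3-j}+d_N^{M^3/4})$.
\end{lem}

\begin{proof}
Let $e$ be the last gap between free visits. By \eqref{eq:e} and Lemma \ref{block}, every gap $e'$ is at most $5e$. Let $z\in S_0$. At a free visit $i$, put $a=d\pi(w_i)$ and $b=dx(w_i)$. At the next free visit, these become $a/\psi'$ and $O(\lambda^{-\gamma e'})a+O(\lambda^{e'/2})b$. So the ratio $\zeta=|b/a|$ becomes at most $\lambda^{-7\eta_1e'}+\zeta/2$. Initially $\zeta=0$, so $\zeta\le2\lambda^{-35\eta_1e}$ throughout. Also $|a|\le\lambda^{-6\eta_1(N-i)}\|w_N\|$. Therefore
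$$
\|w_j\|\le\lambda^{-6\eta_1(N-j)-70\eta_1e}\|w_N\|\le\lambda^{-(N-j)/20}\|w_N\|\qquad\text{for }N-j\ge k:=\lceil e/2\rceil .
$$

The point $z_{N-k}$ is within $d_N^{\kappa/3}$ of $c_{-k}$. So Lemma \ref{center} applies to the line $z_{N-k}+\bbR w_{N-k}$. It remains to compare curvatures. For a parametrized curve $z(t)$, one iterate multiplies $\det(z',z'')$ by the Jacobian and adds $O(\|z'\|^3)$. So the curvature of the image of the cross-section differs from that of the image of the line by at most
$$
C\sum_{j<N-k}\lambda^{(1-\gamma)(N-j)}\big(\|w_j\|/\|w_N\|\big)^3\le\lambda^{k/2}. \qedhere
$$
\end{proof}

\subsection{Pinching of the pieces}

For chains consisting of single points, we fix once and for all a small value $\rho=\rho_0$. We choose it so that for large $n$, the pieces that meet $B(2\rho_0)$ lie in $Q$.

\begin{prop}\label{pieces}
There is $\rho_2>0$ such that the following holds for all large $n$. Let $E$ be a subcontinuum of a piece of level $n$. Suppose that $E$ meets $\Lambda$ and that $d\le b\le\rho_2$ on $E$. Then every $z\in E$ is pinched at all scales $d\ge\max(d(z),b^{2M^2})$.
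\end{prop}

\begin{proof}
Consider a long segment of the backward orbit of $c$ ending at $c$, with $d_N=b^{4M^3}$. By Lemma \ref{block}, it has a last free visit $c_{-e}\ne c$, and $4M^6\le e/\logl b\le12M^6$. Apply Proposition \ref{pull} ii) with $T'=[-b^\theta,b^\theta]$. The resulting tube $S$ contains the ball of radius $b^{2\theta}$ about $c_{-e}$. By Proposition \ref{conseq} i), it therefore contains $F^{-e}(E\cap\Lambda)$.

The continuum $F^{-e}(E)$ lies in $Q$, and $|x\circ F^e|\le b$ on it. So it lies in $S$, within $b^{1-o(1)}$ of the leaf through $c_{-e}$. Hence
$$
|z_{-k}-c_{-k}|\le b^{1/2}\qquad\text{for }z\in E\text{ and }k\le2M^6\logl b .
$$
This proves the claim for the scales in $[b^{2M^2},b]$. For scales up to $\rho_2$, increase $b$. Larger scales are covered by continuity.
\end{proof}

\section{Absence of Secondary Folds}\label{sec:folds}

From now on $n$ is large. We write $R=R_n$, $K_j=K^n_j$ and $\sigma=\sigma_n$. We use $c_{j-R}\in K_j$ as the reference point, and we put $d_j=d(c_{j-R})$.

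\begin{thm}\label{nofold}
There is $\rho_3>0$ such that for all large $n$ and $0<j<R$, if $d_j\le\rho_3$, then $d_j^M\le d\le d_j^{1/M}$ on $K_j$.
\end{thm}

\begin{proof}
Let $\rho_3$ be small. By Proposition \ref{trivial}, there is $\rho_4$ such that the pieces with $d_j>\rho_3$ miss $B(\rho_4)$ for large $n$. Together with Proposition \ref{pieces}, this shows that a piece for which the statement holds consists of pinched points.

Suppose the statement fails, and let $i_0<R$ be the last index for which it does. Let $A$ be the component of $c_{i_0-R}$ in $K_{i_0}\cap\{d_{i_0}^M\le d\le d_{i_0}^{1/M}\}$. It reaches the boundary of this annulus. So $d(A)=[\alpha,\beta]$, where
$$
\beta^{M^2}\le\alpha\le\beta^M,\qquad \beta\le\rho_3^{1/M}.
$$
By Proposition \ref{pieces}, the points of $A$ are pinched.

Let $m\ge1$ be the first time at which $d(z_m)\le d(z)/2$ for some $z\in A$. The reference point shows that $m\le R-i_0$. For $z\in A$ and $0<j<m$, the point $z_j$ is pinched and $d(z_j)\ge\alpha/2$. By \eqref{eq:follow}, any two times at which such an orbit has $d\le2\beta$ differ by at least $M^6\logl(2\beta)$. Also by \eqref{eq:follow}, if $N\le m$ and $z_N$ is pinched at scale $2\beta$, then $z_0,\dots,z_N$ is a chain with $d_N=2\beta$.

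\smallskip
\emph{Step 1. We have $d(z_m)\le2d(z)$ for all $z\in A$.}

Take $z^1\in A$ with $d(z^1_m)\le d(z^1)/2$. If $m=R-i_0$, take the reference point. Let $B$ be the component of $z^1$ in $\{z\in A: d(z_m)\le2d(z)\}$. Suppose $B\ne A$. Then some $z^2\in B$ has $d(z^2_m)=2d(z^2)$.

Each point $p\in F^m(B)$ is pinched at all scales $d\ge\max(d(p),\alpha/4)$. If $m=R-i_0$, this follows from Proposition \ref{pieces}, since $c\in F^m(B)$. So the leaves of $H=x\circ F^m$ through $B$ form a tube. Let $g(X)$ be the value of $H$ on the leaf $\pi=X$, and let $q(X)$ be the point of that leaf with abscissa $g(X)$.

The point $F^m(q(X))$ has the same abscissa as $q(X)$, and it lies within $\lambda^{m/2}$ of $F^m(B)$. By \eqref{eq:pos}, its height above $q(X)$ is $g(X)^2-X+o(X)$. This is negative at $\pi(z^1)$ and positive at $\pi(z^2)$. So for some $X$ in between, $q=q(X)$ is fixed by $F^m$, and $g(X)^2=(1+o(1))X$.

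By Remark \ref{robust}, $q$ is admissible at the times $0<j\le m$, and hence at all times. Its stable leaf lies within $\lambda^{m/2}$ of the leaf $\pi=X$. Since $|g'|\le C\lambda^{-\gamma m}$, the number $X$ differs from $\pi(z^1)$ and $\pi(z^2)$ by at least $C^{-1}\alpha^2\lambda^{\gamma m}\gg\lambda^{m/2}$. So the stable leaf separates $z^1$ from $z^2$, and it meets $B$. Hence $R$ divides $m$, although $m<R$. This contradiction proves Step 1. It also shows that $F^m(A)$ is pinched at scale $2\beta$.

\smallskip
\emph{Step 2. A return with a gap.}

We claim that no $z\in A$ and $0<j<m$ satisfy $8d(z)\le d(z_j)\le\beta/2$. Otherwise, $z_j$ is admissible up to time $m-j\ge M^6\logl(2\beta)$, so it lies on a leaf of that horizon. By \eqref{eq:pos}, this leaf meets $A$ at a point $z'$ with $d(z')\ge0.9\,d(z_j)$. Then
$$
d(z_m)\ge d(z'_{m-j})-\lambda^{(m-j)/2}>d(z')/2-\alpha>2d(z),
$$
which contradicts Step 1.

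Let $A'\subset A$ be a continuum with $d(A')=[\alpha,\beta/100]$. By connectedness, for each $0<j\le m$, either $d(z_j)>\beta/2$ on all of $A'$, or $d(z_j)<8d(z)$ on all of $A'$. Let $N\le m$ be the first time at which the second alternative holds. The leaves of $x\circ F^N$ through $A'$ form a tube, whose base $I$ contains $[2\alpha^2,\beta^2/10^5]$. Let $g(X)$ now be the value of $x\circ F^N$ on the leaf $\pi=X$. Then $g$ is monotone, and $|g(X)|\le9\sqrt X$ on $I$.

\smallskip
\emph{Step 3. A scale with small distortion.}

For $0<i<N$, let $E_i\subset I$ be the projection of the set of points of $A'$ for which $i$ is a free visit. Let $\pi_i$ be the projection along the leaves of $x\circ F^{N-i}$, and put $X_i(X)=\pi_i(F^i(0,X))$. This function is $C^1$ near $E_i$, and $X_i\ge\beta^2/5$ on $E_i$.

The map $(i,X)\mapsto X_i(X)$ is injective on $\bigsqcup_iE_i$. For fixed $i$, this holds because $g$ is monotone. If $i<i'$ gave a common value, there would be $z,z'\in A'$ with
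$$
|z_{N-(i'-i)}-z'_N|\le\lambda^{(N-i')/2}\le(2\beta)^{M^3/2}.
$$
But $d(z_{N-(i'-i)})>\beta/2$ and $d(z_N')<\beta/10$.

Let $C_1$ exceed $1/\mu$ and the constant in \eqref{eq:psi}. Define
$$
\Sigma(X)=\beta^{-1/2}|g'(X)|+\sum_{i\,:\,X\in E_i}\big(X_i^{-1}+C_1X_i^{-3/4}\big)|X_i'(X)| .
$$
Injectivity gives $\int_I\Sigma\le3\log(1/\beta)$. Put $\Delta=10^8$. The integral of $dX/X$ over $[2\alpha^2,\beta^2/(10^5\Delta)]$ is at least $M\log(1/\beta)$. So some $X_*$ in this interval satisfies $X_*\Sigma(X_*)\le3/M$.

Take a point of $A'$ on the leaf $X_*$. Along its orbit, pull back the interval of radius $2\Delta X_*|g'(X_*)|$ about $g(X_*)$. As long as the accumulated distortion is at most $2$, the interval at a free visit $i$ lies within $4\Delta X_*|X_i'|$ of $X_i$. This radius is at most $(12\Delta/M)\min(X_i,\mu)$, so the interval lies in the window. By Proposition \ref{pull}, the logarithm of the total distortion is at most $16\Delta X_*\Sigma(X_*)<\log2$. So the pull-back continues to time $0$. We obtain a tube $S$ whose base contains $[(1-\Delta)X_*,(1+\Delta)X_*]$, and on this base $g$ has distortion at most $2$.

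\smallskip
\emph{Step 4. The contradiction.}

The bounds on $g(X_*)$ and $g(\Delta X_*)$ give $|g'|\le40/\sqrt{\Delta X_*}$. Hence $|g|\le10\sqrt{X_*}$ on $[-200X_*,200X_*]$. Let $S^*$ be the tube over this interval. It contains $c$.

Let $p\in S^*$ and $w=DF^N(p)u$. By Lemmas \ref{graph} and \ref{leaf} iii), we have $F^N(p)\in S^*$ and
$$
|d\pi(w)|\le30\sqrt{X_*}\,|dx(w)|\le1/4,\qquad |dx(w)|\le\beta^{-2M^2}.
$$
Vectors tangent to the leaves are contracted by $\lambda^{N/2}\le(2\beta)^{M^6/2}$. So on $S^*$, the derivative $DF^N$ contracts the norm $|d\pi|+\beta^{3M^2}|dx|$ by the factor $1/2$. Then $\|DF^{lN}(c)\|$ decays exponentially in $l$. This contradicts $\|DF^k(c)u\|=e^{o(k)}$.
\end{proof}

Fix $\rho_3$, the corresponding $\rho_4$, and a small $\rho\le\rho_4$. For large $n$, the sets $K_0,K_1,\dots,K_R$ form a chain with $d_R=\sigma$. Indeed, (C3) follows from Lemma \ref{slow} ii), because $\sigma\ge d(c_R)$ and because $d_j\ge d(c_j)^M$ at a visit $0<j<R$. The same lemma shows that
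$$
a:=\min_{0<j<R}a_j\ge e^{-o(R)} .
$$
By Proposition \ref{pieces}, the points of $K_0$ are pinched at scale $\sigma$. So by \eqref{eq:pos}, for any tube containing $K_0$ whose horizon exceeds $10\logl\sigma+1$, the endpoints of $\pi(K_0)$ are $o(\sigma^2)$ and $(1+o(1))\sigma^2$.

\begin{lem}[Separation]\label{sep}
We have $a\ge\sigma/2$. Let $i<R$ be a free visit, and let $S\supset K_i$ be a tube of horizon $h$. Then no point $z\in S$ of another piece projects to a point of $\pi(K_i)$ at distance at least $\lambda^{h/3}$ from both endpoints.
\end{lem}

\begin{proof}
We first prove the second claim under the assumption $a\ge\lambda^{\eta_1(R-i)/2}$. Let $z$ be such a point. We show by induction on $j$ that it is admissible at time $j$.

If $j\le h$, take the leaf of $S$ through $z$. If $j>h$, take a leaf of horizon $j$ through $z$, which exists by the induction hypothesis. By Lemma \ref{leaf} ii), the chosen leaf meets $K_i$ at some point $z'$. If $j<R-i$, apply Remark \ref{robust} with $p=z_j'$, using \eqref{eq:free}. If $j\ge R-i$, one of $z_j$ and $z_j'$ does not lie in $K_0$. That point is pinched and has $d\ge a$, so we may take it as $p$.

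Thus $z$ has a stable leaf, and this leaf meets $K_i$. This is impossible, since $z$ lies in another piece.

The assumption holds for $i=0$. Take $h=R$. By \eqref{eq:pos}, a point of another piece with $a\le d<\sigma/2$ would contradict the second claim. So $a\ge\sigma/2$. Since $\lambda^{\eta_0(R-i)}\le\sigma$, the assumption now holds for every free visit $i$.
\end{proof}

\begin{cor}\label{sum}
Suppose we are given tubes $S_i\supset K_i$ at some of the free visits $0<i<R$, with distinct horizons $h_i\ge30\logl a_i$. Then the intervals $I_i=\pi(K_i)$ satisfy
$$
\sum_i\int_{I_i}X^{-3/4}\,dX\le C .
$$
\end{cor}

\begin{proof}
Remove a segment of length $2\lambda^{h_i/3}$ from each end of $I_i$. By Lemmas \ref{leaf} ii) and \ref{sep}, the remaining interval is disjoint from every $I_{i'}$ with $h_{i'}>h_i$. So the remaining intervals contribute at most $\int_0^1X^{-3/4}dX$. The removed segments contribute at most $C\sum_h\lambda^{h/12}$.
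\end{proof}

\section{A Priori Bounds}\label{sec:bounds}

\subsection{The shortest piece}

At each free visit $i<R$, project $K_i$ along the leaves of $x\circ F^{R-i}$. Let $D$ be the smallest length of these projections, and suppose it is attained at $m$. We have $D\le2\sigma^2$. Put $k=\lceil20\logl D\rceil$.

\begin{lem}\label{short}
There is $\varepsilon>0$, independent of $n$, with the following property. There is a tube $S_m\supset K_m$ of horizon $k$ that contains no other piece, and whose base is the $\varepsilon|I_m|$-neighborhood of $I_m=\pi(K_m)$. Moreover, $|I_m|=(1+o(1))D$.
\end{lem}

\begin{proof}
Put $J=\lfloor M^4\logl D\rfloor$. If $j=R-m\le J$, then
$$
\sigma\le\diam K_0\le CD\lambda^{-\gamma j}+\lambda^{j/2}\le D^{0.9}+\sigma^2,
$$
which is false. So $m+J<R$.

Consider the vertical segment of radius $D^{1/2}$ about a point of $K_m$. Along it, the vectors $w_j$ with $j\le k$ vary by at most $D^{0.4}$, while $\|w_j\|\ge D^{0.1}$ at its center. By Proposition \ref{growth} and Lemma \ref{tri}, this segment lies in a tube of horizon $k$. By Lemma \ref{leaf} ii), this tube contains $K_m$, and $|I_m|=(1+o(1))D$. Let $S_m$ be its part over the $\varepsilon|I_m|$-neighborhood of $I_m$.

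Suppose that $K_l\subset S_m$, where $0\le l<R$ and $l\ne m$. By Lemma \ref{sep}, $|\pi(K_l)|\le2\varepsilon D$. For $1\le j\le J$, we have
$$
\diam F^j(S_m)\le2D^{0.9}+\tfrac15\rho_*\lambda^{j/2}.
$$
By \eqref{eq:free} and Lemma \ref{sep}, this is less than $a_{m+j}$. So $c\notin F^j(K_l)$ for these $j$, and therefore $l+J<R$.

Let $l'=l+e$ be the first free visit with $l'\ge l$. If $e>0$, then $d_{l'}\ge\sigma/2\ge D$. So Lemma \ref{block} gives $e+k\le J$, and in particular $l'+k<R$. Put $z=c_{l-R}$. We claim that
\begin{equation}\label{eq:closure}
\|DF^{e+k}(z)\|\le C\|DF^k(z_e)\| .
\end{equation}
This is clear if $e=0$ or if $l'$ is shallow. Otherwise put $d=d_{l'}$, so that $|z-c_{-e}|\le d^\theta$. Then $DF^e(z)$ sends each unit vector to $sv+O(1)$ with $|s|\le d^{-1/2}$. The vector $v$ makes an angle $O(d)$ with the leaf through $z_e$. So $\|DF^k(z_e)v\|\le Cd\|DF^k(z_e)\|+C\lambda^{k/2}$. Since $\|DF^k(z_e)\|\ge D^{0.1}$, the claim follows.

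We now estimate $\diam K_{l'+k}$ in two ways. Slide any point of $K_l$ along its leaf in $S_m$ to the vertical line through $z$. It lands within $C\varepsilon D$ of $z$. By Taylor's formula and the contraction of the leaves,
$$
\diam K_{l'+k}\le C\varepsilon D\|DF^{e+k}(z)\|+CD^{3/2}.
$$
By the minimality of $D$, some point of $K_{l'}$ projects at distance $D/2$ from the projection of $z_e$. Slide it to the vertical line through $z_e$. Since $\|DF^k(z_e)u\|\asymp\|DF^k(z_e)\|$, we get
$$
\diam K_{l'+k}\ge C^{-1}D\|DF^k(z_e)\|-CD^{3/2}.
$$
For small $\varepsilon$, these two estimates contradict \eqref{eq:closure}.
\end{proof}

\subsection{The Koebe estimate}

We use two kinds of terminal data $(m,S_m,T_m,I_m)$. The first is given by Lemma \ref{short}, with $T_m$ the base of $S_m$. In the second, $m=R$, $I_R=x(K_0)$, the interval $T_R$ is the $\varepsilon|I_R|$-neighborhood of $I_R$, and $S_R$ is as in Proposition \ref{pull} ii). In both cases, the hypotheses of Proposition \ref{pull} hold, because $a\ge\sigma/2$.

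At the free visits $i<m$, define tubes $S_i$ with bases $T_i$ by pulling back. At each step, we first intersect the base with the window. Put $I_i=\pi(K_i)$.

\begin{prop}\label{koebe}
Suppose that $S_m$ contains no piece other than $K_m$. Then there is a constant $K$, depending on $\varepsilon$ but not on $n$, such that the following holds at each free visit $i<m$. The tube $S_i$ contains no piece other than $K_i$. The composed inverse branch $\psi_i$ is defined on a neighborhood $\hat I_m$ of $I_m$, where it satisfies $|\psi_i''/\psi_i'|\le K/|I_m|$. The image $\hat I_i\subset T_i$ of $\hat I_m$ contains the $|I_i|/K$-neighborhood of $I_i$.
\end{prop}

\begin{proof}
The first claim holds because $F^{m-i}(S_i)\subset S_m$.

Put $\nu=\sigma^{5/2}$. We claim that $-\nu\notin T_i$ for $0<i<m$. Suppose otherwise. By \eqref{eq:pos}, the piece $K_0$ lies above the leaf $\pi=-\nu$. The interval $I_i$ is mapped onto $I_m$ with derivative at most $C\lambda^{-\gamma(m-i)}$. So $|I_i|>2\lambda^{h_i/3}$, where $h_i$ is the horizon of $S_i$. By Lemma \ref{sep}, $K_0$ does not meet the leaf through the midpoint of $I_i$. Hence $K_0\subset S_i$, contrary to the first claim.

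Let $\hat I_m$ be the $t|I_m|$-neighborhood of $I_m$, where $t\ll\varepsilon$. We prove by downward induction on $i$ that
\begin{enumerate}[(a)]
\item $\psi_i$ is defined on $\hat I_m$ and has distortion at most $K_1$;
\item $T_i$ contains the $|\hat I_i|/K_1$-neighborhood of $\hat I_i$.
\end{enumerate}
We will choose $K_1$ first, and then $t$.

Suppose that (a) and (b) hold at a free visit $j$ with $0<j<R$. Put $X_0=\min I_j\ge\sigma^2/5$. Since $-\nu\notin T_j$, we have $|I_j|\le2K_1X_0$. So if $t$ is small in terms of $K_1$, then $\hat I_j$ lies in $[X_0/2,2\max I_j]$ and within $\mu/2$ of $I_j$. In particular, it lies in the window. Moreover,
\begin{equation}\label{eq:hat}
\int_{\hat I_j}X^{-3/4}dX\le2\int_{I_j}X^{-3/4}dX .
\end{equation}

Let $p,q,s\in\hat I_j$ be in monotone order, and let $b$ be the endpoint of $T_j$ beyond $s$. Put
$$
[p,q,s,b]=\frac{|q-s|\,|p-b|}{|p-q|\,|s-b|},\qquad \mathcal E_j=\Big|\int_p^sX^{-3/4}dX\Big| .
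$$
We show that one step of the pull-back multiplies this cross-ratio by at most $e^{C\mathcal E_j}$, where $C$ does not depend on $K_1$ or $t$.

Intersecting with the window replaces $b$ by a point $b'$. This multiplies the cross-ratio by
$$
1+\frac{|p-s|\,|b-b'|}{|s-b'|\,|p-b|} .
$$
At a shallow visit, $|s-b'|\ge\mu/2$. At the upper end of a deep window, $|s-b'|\ge(\max I_j)^{1/2}/2$. At the lower end, $|b-b'|\le X_0^2+\nu\le CX_0^{5/4}$, while $|s-b'|\ge s/2$ and $|p-b|\ge p/2$. In all three cases, the factor is at most $1+C\mathcal E_j$.

Next, write the inverse branch as $\psi(X)=\tilde\psi(\sqrt X)$. The square root has positive Schwarzian derivative, so it does not increase the cross-ratio. By \eqref{eq:psi}, $|\tilde\psi''/\tilde\psi'|(x)\le Cx^{-1/2}$. Put
$$
\varphi(x,x')=\log\Big|\frac{\tilde\psi(x)-\tilde\psi(x')}{x-x'}\Big| .
$$
Then $|\partial_x\varphi|\le C|\sqrt x-\sqrt{x'}|/|x-x'|\le Cx^{-1/2}$. Denote the square roots of the four points by $\tilde p,\tilde q,\tilde s,\tilde b$. The map $\tilde\psi$ changes the logarithm of the cross-ratio by
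$$
\big(\varphi(\tilde s,\tilde q)-\varphi(\tilde p,\tilde q)\big)+\big(\varphi(\tilde p,\tilde b)-\varphi(\tilde s,\tilde b)\big),
$$
which is at most $C\mathcal E_j$. When $m=R$, the first step has no fold. It changes the logarithm by at most $\sigma^{-1/2}|p-s|$.

Now let $p,q,s\in\hat I_m$, let $p_i,q_i,s_i$ be their images under $\psi_i$, and let $b_i$ be the endpoint of $T_i$ beyond $s_i$. Combining the steps, and using \eqref{eq:hat} and Corollary \ref{sum}, we get
\begin{equation}\label{eq:cr}
\frac{|q_i-s_i|}{|p_i-q_i|}\cdot\frac{|p_i-b_i|}{|s_i-b_i|}\le C_0\,\frac{|q-s|}{|p-q|},
\end{equation}
where $C_0$ depends on $\varepsilon$ but not on $K_1$ or $t$. The second factor on the left is at least $1$. Let $q$ tend to $p$ or to $s$, and use both orders. This shows that $|\psi_i'(p)|$ and $|\psi_i'(s)|$ are within a factor $C_0$ of $|p_i-s_i|/|p-s|$. So $\psi_i$ has distortion at most $C_0^2$. Taking $p$ and $s$ to be the endpoints of $\hat I_m$, we then get $|\hat I_i|\le C_0^3|s_i-b_i|$. Thus (a) and (b) hold with $K_1=C_0^3$, and the induction is complete.

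Finally, by (a), each $\mathcal E_j$ is at most $C(|p-s|/|I_m|)\int_{I_j}X^{-3/4}dX$. So \eqref{eq:cr} holds with $\exp(C|p-s|/|I_m|)$ in place of $C_0$. Letting $s\to p$ gives the bound on $\psi_i''/\psi_i'$.
\end{proof}

\begin{thm}\label{bounds}
There are $\tau_1,t_0>0$ such that the following hold for all large $n$.
\begin{enumerate}[i)]
\item No piece other than $K_0$ is contained in $B((1+\tau_1)\sigma)$.
\item The function $x\circ F^R$ has a tube with base $[-t_0\sigma^2,(1+t_0)\sigma^2]$. Its restriction $g_n$ to this base satisfies $|g_n'|\asymp\sigma^{-1}$ and $|g_n''|\le C\sigma^{-3}$.
\item The conclusions of Proposition \ref{koebe} hold for the terminal data with $m=R$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Proposition \ref{koebe} to the tube of Lemma \ref{short}; if $m=0$, use that tube itself. We obtain a tube that contains no piece other than $K_0$, and whose base is a definite neighborhood of $[0,\sigma^2]$. By \eqref{eq:pos}, this proves i).

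Now take $m=R$ and $\varepsilon=\tau_1/4$. Then $S_R\subset B((1+\tau_1)\sigma)$, so Proposition \ref{koebe} applies again. This proves iii). Since $|I_0|\asymp\sigma^2$ and $|I_R|\asymp\sigma$, it also proves ii).
\end{proof}

\section{H\'enon-like Returns}\label{sec:returns}

We now prove the Main Theorem. Fix $t\ll t_0$. Let $\pi_n$ be the projection in the tube of Theorem \ref{bounds} ii), and define
$$
\cV^n=\big\{-t\sigma_n^2\le\pi_n\le(1+t)\sigma_n^2,\ \ |x|\le(\tfrac12+\tfrac1n)\rho_1\big\}.
$$
Orbits starting in $\cV^n$ enter any given neighborhood of $\Lambda$ within a bounded time once $n$ is large. So on $\cV^n$, the factors $\lambda^{\pm\gamma k}$ may be replaced by $e^{o(k)}$.

\subsection{The return map}

We have $x\circ F^R=g_n\circ\pi_n$, so $\Phi^n$ is a reparametrization of $\Psi^n$. On $\cV^n$, we have $|g_n\circ\pi_n|\le(1+Ct)\sigma$. By Lemma \ref{graph}, $F^R$ maps each vertical cross-section of $\cV^n$ onto a graph. By Lemma \ref{leaf} iii), this graph lies in the tube of Theorem \ref{bounds} ii), where $\Phi^n$ is defined. As in \eqref{eq:q}, its projection $q$, viewed as a function of $x$, satisfies
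$$
q=x^2+o(\sigma^2),\qquad q'=2x+o(\sigma),\qquad q''=2+o(1).
$$
The second coordinate of $\Phi^n\circ F^R$ equals the first coordinate of $\Phi^n$. Hence $\cR^n(F)=(f_n(x,y),x)$ with $f_n=h_n\circ p_n$, where
$$
h_n(s)=\sigma^{-1}g_n(\sigma^2s),\qquad p_n(x,y)=\sigma^{-2}q(\sigma x),
$$
and $q$ corresponds to the cross-section with abscissa $\sigma y$. This proves iv).

We restrict $\cR^n(F)$ to the square $I^n\times I^n$, where $I^n=h_n([-t,1+t])$. This interval contains a definite neighborhood of $\sigma^{-1}x(K_0)\ni0$. So $f_n(\cdot,y)$ has exactly one critical point in $I^n$, and this point is non-degenerate.

With $H=x\circ F^R$, we have
$$
|\partial_yf_n|\circ\Phi^n=|\Jac F^R|\cdot\frac{|\partial_yH|\circ F^R}{|\partial_yH|}.
$$
Since $|\partial_yH|\asymp\sigma^{-1}$ on the tube, the last factor is bounded above and below. Proposition \ref{subexp} bounds the derivatives of the right-hand side by $\lambda^Re^{o(R)}$, and those of $(\Phi^n)^{-1}$ by $e^{o(R)}$. This proves iii).

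\subsection{The charts}

Clearly $K^n_0\Subset\cV^n$. So $\cV^n$ contains the periodic domain $F^{j+kR_n}(\cD^n)$ around $K^n_0$, for suitable $j$ and large $k$.

The piece $K^n_0$ contains at least two pieces of level $n+1$. So Theorem \ref{bounds} i) gives $(1+\tau_1)\sigma_{n+1}\le\sigma_n$. The leaves of the two levels differ by at most $\lambda^{R_n/2}\ll\sigma_n^2$. Hence $\cV^{n+1}\Subset\cV^n$.

For $z\in\cV^n$, let $\ell_k$ be the differential of $x\circ F^{R-k}$ at $z_k$. We claim that
\begin{equation}\label{eq:sharp}
\|\ell_k\|\le e^{o(k)}\|\ell_0\|\qquad\text{for }0\le k\le R ,
\end{equation}
uniformly as $k,n\to\infty$. At $z=c$, we have $\ell_k(w_k)=\ell_0(u)$ and $\ell_k(v_k)=dx(v_R)$, while $|\det(v_k,w_k)|=|\Jac F^k|$. So
$$
\|\ell_k\|\le e^{o(k)}\|\ell_0\|+\lambda^{R-k}e^{o(R)},
$$
which gives \eqref{eq:sharp} at $c$. At a free visit $i$, the ratio $\|\ell_0\|/\|\ell_i\|$ is comparable to the derivative of the map $\hat I_0\to\hat I_i$. This map has bounded distortion, so \eqref{eq:sharp} holds at the free visits for all $z\in\cV^n$. Finally, $d_i\ge e^{-o(i)}$ at a free visit $i>0$. By Lemma \ref{block}, the first free visit after $k$ is $k+o(k)$. This proves the claim.

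Let $\vartheta_n$ be the slope of the leaves of level $n$. On $\cV^{n+1}$, apply \eqref{eq:wedge} to the fields $\vartheta^{(k)}$ from the proof of Lemma \ref{leaf}, and sum over $k\ge R_n$. By \eqref{eq:sharp}, the exponents $a$ and $\gamma$ may be taken to be $o(1)$. Thus
$$
\|\vartheta_{n+1}-\vartheta_n\|_{C^{r-1}}\le\lambda^{R_n}e^{o(R_n)} .
$$
The chart $\Psi^n$ and its inverse have $C^r$-norm at most $e^{o(R_n)}$, since $\pi_n=g_n^{-1}\circ x\circ F^{R_n}$. In this chart, the leaves of level $n+1$ are the solutions of a differential equation whose right-hand side has $C^{r-1}$-norm at most $\lambda^{R_n}e^{o(R_n)}$. Hence $\pi_{n+1}-\pi_n$ obeys the same bound. Summing over $n$ bounds $\Psi^n$ uniformly in $C^{r-1}$. Its inverse is bounded too, because $\partial_y\pi_n\asymp1$. This proves ii).

\subsection{The limit set}

Suppose that a component $Z=\bigcap_nK^n_{j_n}$ of $\Lambda$ is not a point, where $0\le j_n<R_n$. By Proposition \ref{trivial}, $j_n\to\infty$. Fix $k$ with $\lambda^{k/2}\le\frac12\diam Z$. Let $i=i_n$ be the last free visit with $i\le j_n-k$, and let $i'$ be the next one. Since the leaves through $K^n_i$ are contracted,
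$$
\tfrac12\diam Z\le C\lambda^{-\gamma(k+i'-i)}|I_i| .
$$
If $i'$ is deep, then $|I_i|\le d_{i'}^{1/(3M)}$ by Proposition \ref{pull}. By \eqref{eq:e}, it follows that $d_{i'}$ is bounded below. So $j_n-i_n$ is bounded, and $|I_i|$ is bounded below.

By Theorem \ref{bounds} iii), the tube $S_i$ then contains a neighborhood of fixed size of the component $Z'=F^{i_n-j_n}(Z)$. There are only finitely many possibilities for $Z'$. So for large $n$, this neighborhood contains the piece of level $n-1$ around $Z'$. That piece contains a second piece of level $n$, contrary to Theorem \ref{bounds} iii).

Thus all components of $\Lambda$ are points. The coding by pieces is therefore a conjugacy between $F|_\Lambda$ and the odometer $\varprojlim\bbZ/R_n\bbZ$. This proves v).

\subsection{A periodic strip}

It remains to prove the last assertion of i). Put $\nu=\lambda^{R/2}$ and $\nu_0=\lambda^{R/4}$. Let $h(X)$ be the value of $\pi_n\circ F^R$ at the point of the leaf $\pi_n=X$ with the same abscissa as $c_{-R}$. Then $h=q\circ g_n$, $|h'|\le C$, and $|\pi_n\circ F^R-h\circ\pi_n|\le C\nu$ on $\cV^n$.

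The graph defining $q$ passes through $c$. There, both its slope and $\vartheta_n$ are $O(\nu)$. So $h$ has a unique turning point $X_0$, where $h(X_0)=O(\nu)$ and $g_n(X_0)=O(\nu)$. Put $b=h(0)$. By \eqref{eq:pos}, both $b$ and $X_0$ are at least $e^{-o(R)}$.

We claim that $h(b)<b-\nu_0$ if $R_{n+1}/R\le R/C$ with $C$ large. Suppose not. Wherever $h\ge b/2$, we have $|h'|\ge e^{-o(R)}$. So $h$ is not decreasing on $[0,b]$, and $X_0\le(1-C^{-1})b$. Since $h$ is increasing beyond $X_0$, induction gives
$$
\pi_n(c_{lR})\ge b-C^l\nu_0\ge(1-o(1))b\qquad\text{for }1\le l\le R_{n+1}/R .
$$
Then $\sigma_{n+1}^2\ge b/2$, and $K^{n+1}_0$ meets the leaf $\pi_n=X_0$. So $K^{n+1}_R$ has a point with $d=O(\nu)$. This contradicts Lemma \ref{sep} at level $n+1$, and the claim is proved.

Choose $1\ll C_1\ll C_2$, and let $\cU$ be the part of $\cV^n$ over $[-C_1\nu,b+C_2\nu]$. By the claim, $F^R$ maps $\cU$ into its interior. As $c\in\cU$, minimality gives $\Lambda\cap K_0\subset\operatorname{int}\cU$.

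Suppose that $z$ and $z_i$ both lie in $\cU$, where $0<i<R$. The point $z$ is within $C\nu$ of a leaf through $K_0$. So $z_{i+R}\in\cU$ is within $\lambda^{R/3}$ of a point $p\in K_i$. By Lemma \ref{sep}, $\pi_n(p)=b+O(\lambda^{R/3})$. Then $p_R\in K_i$ satisfies $\pi_n(p_R)\le b-\nu_0/2$, which contradicts Lemma \ref{sep}. So the interior of $\cU$ is $R$-periodic. This completes the proof of the Main Theorem. \qed

\end{document}
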